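\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\sn}{\mathsf s}
\newcommand{\cs}{\mathsf c}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Blow up rates for critical wave maps]{The range of blow up rates for critical co-rotational wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask for which scales $\lambda(t)$ there is a co-rotational wave map $\R^{2+1}\to S^2$ blowing up at $t=0$ in the form $u=Q(r/\lambda(t))+\eps$. Gao and Krieger obtained all powers $t^{1+\nu}$, $\nu>0$. We prove a necessary condition on $\lambda$ which, at the resolution of dyadic time intervals, is also sufficient. For functions built from exponentials and logarithms, the exact criterion is $\int_0\lambda^2t^{-3}\,dt<\infty$. This integral converges for every finite energy blow up solution, which improves Struwe's bound $\lambda=o(t)$. At the other end of the range, every smooth increasing function vanishing to infinite order at $0$ is the scale of a smooth solution.
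\end{abstract}

\maketitle

\section{Introduction}

A wave map from $\R^{2+1}$ to the sphere $S^2\subset\R^3$ is a solution of
\[
\Phi_{tt}-\Delta\Phi=(|\nabla\Phi|^2-|\Phi_t|^2)\Phi .
\]
It is \emph{co-rotational} if $\Phi=(\sin u\cos\theta,\sin u\sin\theta,\cos u)$ in polar coordinates, with $u=u(t,r)$. The equation then becomes
\begin{equation}\label{eq:WM}
u_{tt}=u_{rr}+\frac1ru_r-\frac{\sin 2u}{2r^2},
\end{equation}
with the conserved and scale invariant energy
\[
E(u)=\int_0^\infty\Big(u_t^2+u_r^2+\frac{\sin^2u}{r^2}\Big)r\,dr .
\]
The ground state is $Q(r)=2\arctan r$, and we write $Q_\lambda(r)=Q(r/\lambda)$. Thus $\lambda$ is a length, the reciprocal of the parameter used in \cite{KST,GK}. Our solutions are defined for $0<t\le T$, and the singular time is $t=0$.

Struwe \cite{St} proved that a singularity forms by concentration of a harmonic map at a scale $\lambda=o(t)$, along a sequence of times. The soliton resolution theorem \cite{DKMM,JL} describes the solution in the cone $r\le t$, for all small $t$, as a finite sum of such bubbles. In degree one and below the energy $3E(Q)$ there is a single bubble \cite{CKLS}. We call a positive function $\lambda(t)=o(t)$ a \emph{blow up rate} if some finite energy solution satisfies
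\begin{equation}\label{eq:rate}
\lim_{t\to0}\int_0^t\Big(u_t^2+\eps_r^2+\frac{\eps^2}{r^2}\Big)r\,dr=0,\qquad \eps=u-Q_{\lambda(t)}.
\end{equation}
The solution determines $\lambda$ up to asymptotic equivalence, that is, up to a factor $1+o(1)$.

Several families of rates are known. Krieger, Schlag and Tataru \cite{KST} constructed $\lambda=t^{1+\nu}$ for $\nu>\frac12$, and Gao and Krieger \cite{GK} reached all $\nu>0$. Rapha\"el and Rodnianski \cite{RR} found a stable regime with $\lambda\approx te^{-\sqrt{|\log t|}}$; see also \cite{RS,Ki}. Rodriguez \cite{Ro} obtained $\lambda\approx t^2/|\log t|$. Jendrej, Lawrie and Rodriguez \cite{JLR} obtained $\lambda\approx t^{1+\nu}/|\log t|$, $\nu>\frac92$, by prescribing the radiation, and showed that this radiation determines the rate. Jeong \cite{Je} constructed smooth solutions with $\lambda\approx t^n|\log t|^{-n/(n-1)}$, $n=2,3,\dots$ Related results include general scales in infinite time \cite{Pi}, oscillating rates for the quintic wave equation \cite{DHKS}, and recent work on higher equivariance classes \cite{JK,KP,JYZ}. As far as we know, no finite time rate slower than that of \cite{RR} or faster than all powers has been constructed for \eqref{eq:WM}, and no general restriction beyond $\lambda=o(t)$ has been proved.

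To state the main theorem, put $\omega(t)=\lambda(t)/t$, $I_j=[2^{-j-1},2^{-j}]$, and
\[
\Sigma(\lambda)=\sum_{j\gg1}\Big[\big(\sup_{I_j}\omega\big)^2+\big(\osc_{I_j}\,(\omega\log\omega)\big)^2\Big].
\]
We call $\lambda$ \emph{tame} if $\lambda(s)/\lambda(t)\to1$ whenever $t\to0$ and $s/t\to1$. Every regularly varying function is tame.

\begin{theorem}\label{thm:main}
{\rm(a)} Every blow up rate is asymptotic to a function $\lambda$ with $\Sigma(\lambda)<\infty$.

{\rm(b)} Conversely, let $\lambda>0$ satisfy $\Sigma(\lambda)<\infty$. Then there is a blow up rate $\tilde\lambda$ with $\sup_{I_j}\tilde\lambda/t=\sup_{I_j}\lambda/t$ for all large $j$. If $\lambda$ is tame, then $\lambda$ itself is a blow up rate.
\end{theorem}

This determines, with no further hypothesis, the possible sequences of dyadic maxima up to asymptotic equivalence. It also determines all tame rates. Part (b) rests on the following construction.

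\begin{theorem}\label{thm:constr}
Let $\lambda$ be positive and $C^2$ for small $t>0$, with $\lambda(0+)=0$. Assume that
\[
g(t):=t^{1/2}\Big(|\lambda''|\log\Big(2+\frac t\lambda\Big)+\frac{(\lambda')^2}{\lambda}\Big)
\]
is square integrable near $0$. Then $\lambda$ is a blow up rate. The solution $u=Q_\lambda+\eps$ can be chosen with energy arbitrarily close to $E(Q)$, and with
\begin{equation}\label{eq:loc}
\int_0^t\Big(\eps_t^2+\eps_r^2+\frac{\eps^2}{r^2}\Big)r\,dr\lesssim\int_0^{2t}g(s)^2\,ds .
\end{equation}
Suppose instead that $\lambda$ is positive for $t>0$, nondecreasing, smooth up to $t=0$, and vanishes there to infinite order. Then $g\in L^2$, and the wave map can be chosen $C^\infty$ for $t>0$.
\end{theorem}

For $\lambda=t^{1+\nu}$, $\nu>0$, this gives the rates of \cite{GK}, with the bound $t^{2\nu}\log^2t$ in \eqref{eq:loc}. The first half of the condition $\Sigma<\infty$ holds for any number of bubbles:

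\begin{theorem}\label{thm:univ}
For every finite energy solution of \eqref{eq:WM} on $(0,T]$ there is an integer $\ell$ such that
\[
\int_0^T\sup_{0<r\le t/2}r^2|u(t,r)-\ell\pi|^2\,\frac{dt}{t^3}<\infty .
\]
In particular, the scale of the widest bubble satisfies
\begin{equation}\label{eq:dini}
\int_0\frac{\lambda(t)^2}{t^3}\,dt<\infty .
\end{equation}
\end{theorem}

Recall that a logarithmico-exponential function \cite{Ha} is obtained from $t$ and real constants by finitely many arithmetic operations, exponentials and logarithms.

\begin{cor}\label{cor}
Let $\lambda>0$ be logarithmico-exponential, or tame with $\lambda/t$ nondecreasing. Then $\lambda$ is a blow up rate if and only if \eqref{eq:dini} holds.
\end{cor}

For example, $t|\log t|^{-\alpha}$ is a blow up rate exactly when $\alpha>\frac12$. The functions $e^{-1/t}$ and $\exp(-e^{1/t})$ are rates of smooth solutions. In fact every positive nondecreasing function has a minorant as in the last part of Theorem~\ref{thm:constr}, so smooth solutions can collapse arbitrarily fast. The oscillation term in $\Sigma$ cannot be omitted. The function $t|\log t|^{-1/2}(\log|\log t|)^{-\beta}$ is a rate exactly when $\beta>\frac12$, whereas its product with $2+\sin\log t$ is a rate exactly when $\beta>\frac32$.

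\section{Some remarks on the results}

In \cite{KST,GK} one builds an approximate solution with error $O(t^N)$ and removes the error by solving a wave equation from $t=0$. The successive corrections gain powers of $\lambda/t$, so this accuracy is not available when $\lambda/t$ decays logarithmically. We treat $r$ as the evolution variable instead. This is a classical device for waves in one space dimension, and the corrections in \cite{KST} are already normalized by their data at $r=0$. The proofs have three parts.
\begin{itemize}
\item The cone $r<t$ is the domain of determinacy of the half axis $\{r=0,\ t>0\}$ for the evolution in $r$. We prescribe the scale on the axis and solve outwards. The potential is integrable in this direction, so no spectral theory is needed.
\item For Theorem~\ref{thm:univ} we go inwards, starting from the finite flux through the boundary of the cone. We use the Bogomol'nyi factorization, as in \cite{RS,RR}. The first step is a variant of the characteristic estimates of \cite{CTZ,STZ1}.
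\item For Theorem~\ref{thm:main}(a) we show that $\lambda|\log\lambda|$ is concave on each dyadic time interval, up to a square summable error. The use of such a corrected parameter, and of quadratic corrections to its derivative, follows \cite{JL2,Ro,JLR}. Our correction is nonlocal, and it turns the quadratic terms into an exact square.
\end{itemize}

The results have three limitations. We do not classify, up to $1+o(1)$, the rates that oscillate on time scales much shorter than $t$. The oscillation bound in Theorem~\ref{thm:main}(a) is proved only for one bubble. Finally, apart from the smooth case we work in the energy class, and we do not reprove the $H^{1+\nu-}$ regularity of \cite{GK}.

We use the standard Cauchy theory \cite{STZ2,SS} in the following form. Normalize $u(t,0)=0$ and regard $v=u/r$ as a radial function on $\R^4$. Finite energy data have a maximal solution, which is continuous in the energy space and has $v\in L^3_tL^6_x$ locally. Uniqueness in this class holds in truncated light cones. The solution continues as long as this norm stays finite near the axis. Smoothness persists, and on compact time intervals every solution is a limit of smooth ones. The energy bounds $\|u\|_{L^\infty}$, as well as the flux $\int((u_t\pm u_r)^2+r^{-2}\sin^2u)\,r\,dr$ through any null segment $t\mp r=\text{const}$.

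In Sections~\ref{sec:univ} and~\ref{sec:mod} we integrate by parts as for smooth solutions. The resulting inequalities concern compact time intervals and pass to the limit. Throughout,
\[
\sn=\sin Q_{\lambda(t)}=\frac{2r\lambda}{r^2+\lambda^2},\qquad \cs=\cos Q_{\lambda(t)} .
\]

\section{Construction of solutions with a prescribed scale}

Here we prove Theorem~\ref{thm:constr}. Put $\bar g(t)=\|g\|_{L^2(0,t)}$. Since $|(\sqrt\lambda)'|\le g^{1/2}t^{-1/4}$, H\"older's inequality gives $\lambda/t\lesssim\bar g(t)$. Also
\[
\int_{t/2}^t\Big(|\lambda''|\log\Big(2+\frac s\lambda\Big)+\frac{(\lambda')^2}\lambda\Big)ds\lesssim\bar g(t),
\]
so $|\lambda'(t)|\lesssim\bar g(t)$ by the mean value theorem. On $[t/2,t]$ the function $(\lambda')^2\log(2+s/\lambda)$ therefore has variation $O(\bar g(t)^2)$, and its mean is $O(\bar g(t)\sup\omega\log(2+1/\omega))$. Hence
\begin{equation}\label{eq:kin}
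\frac\lambda t\to0,\qquad\lambda'\to0,\qquad\int_0^t(\partial_tQ_\lambda)^2r\,dr\lesssim(\lambda')^2\log\Big(2+\frac t\lambda\Big)\to0 .
\end{equation}

Fix a small $T$ and let $\Gamma=\{0<r<t,\ t+r<2T\}$. For $(t,r)\in\Gamma$, the triangle $\Delta(t,r)=\{(s,\rho):0<\rho<r-|s-t|\}$ lies in $\Gamma$. The function $u=Q_\lambda+\eps$ solves \eqref{eq:WM} if
\begin{equation}\label{eq:side}
\eps_{rr}+\frac1r\eps_r-\frac1{r^2}\eps-\eps_{tt}=F_0+\cN(\eps),
\end{equation}
where
\[
F_0=\partial_t^2Q_\lambda=-\frac{2r\lambda''}{r^2+\lambda^2}+\frac{4r\lambda(\lambda')^2}{(r^2+\lambda^2)^2},\qquad
\cN(\eps)=-\frac2{r^2}\int_0^\eps\sin^2(Q_\lambda+\sigma)\,d\sigma .
\]
These satisfy
\begin{gather}
\int_0^t|F_0|\,dr+\sup_r r|F_0|\lesssim t^{-1/2}g(t),\label{eq:F0}\\
|\cN(\eps_1)-\cN(\eps_2)|\le4r^{-2}(\sn^2+\eps_1^2+\eps_2^2)|\eps_1-\eps_2|.\label{eq:Nlip}
\end{gather}

\subsection{The linear problem}
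For a function $F$ on $\Gamma$ put $\|F\|=\big\|t^{1/2}\int|F(t,r)|\,dr\big\|_{L^2(0,2T)}$.

\begin{lemma}\label{lem:lin}
If $\|F\|<\infty$, then \eqref{eq:side} with right side $F$ has a solution $\eps=\cS F$. The operator $\cS$ is linear, commutes with time translations, and satisfies
\begin{gather}
|\cS F(t,r)|\le\iint_{\Delta(t,r)}\min\big(\tfrac12,\sqrt{s/t}\,\big)|F(s,\rho)|\,ds\,d\rho,\label{eq:ker}\\
\Big\|t^{1/2}\sup_r\frac{|\cS F|}r\Big\|_{L^2_t}+\sup_\Gamma\sqrt{t/r}\,|\cS F|\lesssim\|F\|.\label{eq:max}
\end{gather}
Moreover, $z=r^{1/2}\cS F$ satisfies $z=\frac12\iint_\Delta H$, where $H=\frac3{4r^2}z+r^{1/2}F$.
\end{lemma}

\begin{proof}
The equation for $z$ is $z_{rr}-z_{tt}-\frac3{4r^2}z=r^{1/2}F$. Its Riemann function is classical \cite{Co}. Put
\[
X=\frac{r^2+\rho^2-(t-s)^2}{2r\rho}.
\]
Then $X_r^2-X_t^2=(X^2-1)/r^2$ and $X_{rr}-X_{tt}=2X/r^2$. So the Legendre function $P_{1/2}(X)$ solves the homogeneous equation, and it equals $1$ on $|t-s|=r-\rho$. We set
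\[
\cS F(t,r)=\frac12\iint_{\Delta(t,r)}\sqrt{\rho/r}\,P_{1/2}(X)F(s,\rho)\,ds\,d\rho .
\]
In $\Delta$ we have $X\ge1$, and
\[
0<P_{1/2}(X)=\frac1\pi\int_0^\pi\big(X+\sqrt{X^2-1}\cos\theta\big)^{1/2}d\theta\le\sqrt X .
\]
Clearly $\rho X/r\le1$. Also $\rho X/r\le3s/t$. Indeed, if $r\le t/2$ then $s\ge t/2$, and if $r\ge t/2$ we use $r^2-(t-s)^2\le2rs$ and $\rho^2\le rs$. This proves \eqref{eq:ker}. Thus
\[
t^{1/2}|\cS F(t,r)|\le\int_{t-r}^{t+r}s^{1/2}\int|F(s,\rho)|\,d\rho\,ds,
\]
and \eqref{eq:max} follows from the Hardy--Littlewood maximal theorem and the Cauchy--Schwarz inequality. For smooth $F$ vanishing near the axis, the last assertion is d'Alembert's formula. The general case follows by density and \eqref{eq:max}.
\end{proof}

\subsection{The fixed point}
We solve $F=F_0+\cN(\cS F)$. The potential $\sn^2/r^2$ is not small, but $\int_0^\infty\sn^2\,dr/r=2$. Choose $0=c_0<c_1<\dots<c_n=\infty$ so that each range $c_{i-1}<r/\lambda<c_i$ contributes $2/n$ to this integral. Let $\Gamma_i=\Gamma\cap\{r\le c_i\lambda(t)\}$. For small $T$ we have $c_{n-1}|\lambda'|\le1$, and then
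\[
(t,r)\in\Gamma_i\quad\Longrightarrow\quad\Delta(t,r)\subset\Gamma_i .
\]
Put $\|F\|_i=\|F\mathbf 1_{\Gamma_i\setminus\Gamma_{i-1}}\|$ and $\|F\|_Y=\sum_i2^{-i}\|F\|_i$. By \eqref{eq:max},
\[
\sup_t\int|\cS F|^2\,\frac{dr}r\le C_n\|F\|_Y^2 .
\]
If $\|F_1\|_Y,\|F_2\|_Y\le\delta_0$, then \eqref{eq:Nlip} and \eqref{eq:max} give
\begin{equation}\label{eq:contr}
\|\cN(\cS F_1)-\cN(\cS F_2)\|_i\le C\Big(\frac1n+C_n\delta_0^2\Big)\sum_{l\le i}\|F_1-F_2\|_l ,
\end{equation}
with $C$ absolute. Multiply by $2^{-i}$ and sum. Taking first $n$ large and then $\delta_0$ small, we get Lipschitz constant at most $\frac12$ in $Y$. By \eqref{eq:F0}, $\|F_0\|_Y\lesssim\bar g(2T)$. So for small $T$ there is a unique fixed point in the ball of radius $\delta_0$, and $\|F\|\lesssim\bar g(2T)$. Put $\eps=\cS F$. By uniqueness, decreasing $T$ only restricts the solution.

\subsection{The energy of the correction}
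Let $g_1=g+t^{1/2}\sup_r|\eps|/r$ on $(0,2T)$, so that $\|g_1\|_{L^2}\lesssim\bar g(2T)$. From \eqref{eq:F0} and $|\cN(\eps)|\le2|\eps|/r^2$ we get $|H|\lesssim(rt)^{-1/2}g_1(t)$. Lemma~\ref{lem:lin} gives
\[
(z_r\pm z_t)(t,r)=\int_0^rH(t\pm(r-\rho),\rho)\,d\rho .
\]
Hence, for $t\le T$ and $x=t-r$,
\begin{gather*}
|z_r+z_t|\lesssim t^{-1/2}\int_0^r\rho^{-1/2}g_1(t+r-\rho)\,d\rho,\\
|z_r-z_t|\lesssim\int_1^\infty(\sigma-1)^{-1/2}\sigma^{-1/2}g_1(\sigma x)\,d\sigma .
\end{gather*}
By Minkowski's inequality, both have norm $O(\|g_1\|_{L^2})$ in $L^2(0<r<t)$. In the second case this uses $\int_1^\infty(\sigma-1)^{-1/2}\sigma^{-1}d\sigma=\pi$. Together with the bound on $\int\eps^2\,dr/r$, and with $T$ replaced by $t$, this proves \eqref{eq:loc}.

Extend $(u,u_t)(T,\cdot)$ from $r<T$ so that it equals $(\pi,0)$ for $r\ge2T$. Since $u(T,T)\to\pi$ as $T\to0$, this can be done with total energy $E(Q)+o(1)$. In the cone $u$ is bounded, so
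\[
\|u/r\|_{L^6(\R^4;\,r<t)}^3\lesssim\sup_r\frac{|u|}r\lesssim\frac1\lambda+t^{-1/2}g_1(t).
\]
The right side is locally integrable in $t>0$. By the Cauchy theory, the solution with these data exists on $(0,T]$ and equals $u$ in the cone. Now \eqref{eq:rate} follows from \eqref{eq:loc} and \eqref{eq:kin}.

\subsection{Smoothness}
Let $\lambda$ be smooth, nondecreasing and flat at $0$, and extend it by zero to $t<0$. The Landau--Kolmogorov inequality on $(-\infty,t]$ gives $|\lambda^{(k)}|\lesssim\lambda^{1-\delta}$ for all $k$ and all $\delta>0$. In this subsection $\delta$ is arbitrarily small, and constants depend on $k$ and $\delta$. It follows that $g$ is bounded, that $|\partial_t^kQ_\lambda|\lesssim\lambda^{-\delta}\sn$ for $k\ge1$, and that $\int_0^t|\partial_t^kF_0|\,dr\lesssim\lambda^{1-\delta}$. We claim that
\begin{equation}\label{eq:smooth}
|\partial_t^k\eps(t,r)|\lesssim r\,\lambda(t+r)^{1-\delta}\quad\text{in }\Gamma .
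\end{equation}

It suffices to prove this uniformly for the Picard iterates, which are smooth in $t$. Fix $y\le2T$ and work in $\Gamma\cap\{t+r<y\}$. Define $Y'$ like $Y$, starting from the norm $\sup_t\int|F|\,dr$. By \eqref{eq:ker}, $|\cS F|\lesssim r\|F\|_{Y'}$. The proof of \eqref{eq:contr} shows that $F\mapsto4r^{-2}(\sn^2+\eps^2)|\cS F|$ has bound $\frac12$ on $Y'$. This gives \eqref{eq:smooth} for $k=0$.

For $k\ge1$, assume \eqref{eq:smooth} for lower orders and put $Z=\sum_{l<k}|\partial_t^l\eps|$. Write $r^2\cN(\eps)=-2\eps\int_0^1\sin^2(Q_\lambda+\sigma\eps)\,d\sigma$. Leibniz' rule gives
\[
\partial_t^k\cN(\eps)=-2r^{-2}\sin^2(Q_\lambda+\eps)\,\partial_t^k\eps+O\big(r^{-2}Z(\lambda^{-\delta}\sn^2+Z^2)\big).
\]
The first term is absorbed as before. It remains to bound the second by $\lambda(y)^{1-\delta}$ in $Y'$. For $Z^3/r^2$ this is immediate. If $r\le\lambda(t)^{1/2}$, then $\lambda(t+r)\lesssim\lambda(t)$ because $\lambda^{1/4}$ is Lipschitz, and so $Z\lesssim r\lambda(t)^{1-\delta}$. If $r\ge\lambda(t)^{1/2}$, we use $Z\lesssim r$ and $\int_{\sqrt\lambda}^\infty\sn^2\,dr/r\lesssim\lambda$. This proves \eqref{eq:smooth}.

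So all time derivatives of $v=u/r$ are bounded in $\Gamma$ near $t=T$. The equation reads $\Delta_{\R^4}v=v_{tt}+f(r^2,v)$ with $f$ smooth. Elliptic regularity gives smoothness across the axis. Away from the axis, the equation bounds all $r$-derivatives inductively, up to $r=t$. The data at time $T$ therefore have a smooth extension, and smoothness persists for $t>0$. This completes the proof of Theorem~\ref{thm:constr}.

\section{Interlude: a first order system and the universal bound}\label{sec:univ}

Let $u$ be any finite energy solution on $(0,T]$. The variables $p=u_t$ and $w=u_r-r^{-1}\sin u$ satisfy
\begin{equation}\label{eq:dirac}
p_t=w_r+\frac{1+\cos u}rw,\qquad w_t=p_r-\frac{\cos u}rp .
\end{equation}
Consequently
\begin{equation}\label{eq:en}
\partial_t\big(r(p^2+w^2)\big)=\partial_r(2rpw),
\end{equation}
and, for any weight $m(t,r)$,
\begin{multline}\label{eq:vir}
\partial_r\big(m(p^2+w^2)\big)-\partial_t(2mpw)\\
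=m_r(p^2+w^2)-2m_tpw+\frac{2m}r\big(p^2\cos u-(1+\cos u)w^2\big).
\end{multline}

The flux through $r=t$ is finite. Hence $u(t,t)$ tends to a multiple of $\pi$ as $t\to0$. Adding a multiple of $\pi$ to $u$, we may assume that the limit is $\pi$. Then $\int_0^T|u(t,t)-\pi|^2\,dt/t<\infty$.

\begin{lemma}\label{lem:ray}
Let $e(t)$ be the value of $t^2u_t^2+t^2u_r^2+(u-\pi)^2$ at $r=t/2$. Then $\int_0^{T/2}e(t)\,dt/t<\infty$.
\end{lemma}

\begin{proof}
Use the coordinates $x=t-r$, $y=t+r$, and put $\alpha=\sqrt r(p+w)$, $\beta=\sqrt r(p-w)$. By \eqref{eq:dirac},
\[
\partial_x\alpha=-\frac{\frac12+\cos u}{y-x}\,\beta,\qquad\partial_y\beta=\frac{\frac12+\cos u}{y-x}\,\alpha .
\]
Fix $y_1>0$. For $0\le s\le\frac13$, let $A(s)$ and $B(s)$ be the norms of $\alpha(sy,y)$ and $\beta(sy,y)$ in $L^2(y_1<y<T)$. Integrating $\partial_x\alpha^2+\partial_y\beta^2=0$ over $\{0<x<sy,\ y_1<y<T\}$ gives
\[
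sB(s)^2\le A(s)^2+\int_0^{sT}\beta(x,T)^2\,dx\le A(s)^2+CE .
\]
The equation for $\alpha$ gives $A(s)\le A(0)+C\int_0^sB$, and $A(0)^2\lesssim E$. Thus
\[
A(s)\lesssim\sqrt E+\int_0^s\sigma^{-1/2}A(\sigma)\,d\sigma .
\]
By Gronwall's inequality, $A(s)+\sqrt s\,B(s)\lesssim\sqrt E$, uniformly in $y_1$.

Next, $2\partial_xu=r^{-1/2}\beta-r^{-1}\sin u$. Gronwall's inequality in $x$ gives
\[
|u-\pi|(y/3,y)\lesssim|u-\pi|(0,y)+y^{1/2}\int_0^{1/3}|\beta(sy,y)|\,ds .
\]
The right side lies in $L^2(dy/y)$. Since the line $x=y/3$ is $r=t/2$, the lemma follows.
\end{proof}

Define
\[
\eta(t)^2=t+\int_0^{T/2}e(s)\min\Big(\frac st,\frac ts\Big)\frac{ds}s .
\]
Then
\begin{equation}\label{eq:eta}
\int_0^T\eta^2\,\frac{dt}t<\infty,\qquad\eta(t)\to0,\qquad\frac{\eta(s)}{\eta(t)}\le\max\Big(\frac st,\frac ts\Big)^{1/2}.
\end{equation}
From now on we fix a small $t_0$, replace $u$ by $u(t_0t,t_0r)$, and write
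\[
\eta=\eta(t_0),\qquad L=\log(1/\eta),\qquad J_n=[2^{-n},2^n].
\]
Constants do not depend on $t_0$, and $o(1)$ refers to $t_0\to0$. On the ray $r=t/2$, for $t\in J_6$, we have $\int(p^2+w^2)\,dt\lesssim\eta^2$. By Sobolev's inequality, also $|u-\pi|\lesssim\eta$ there.

Where $0<u<2\pi$, define the local scale $\Lambda=r\cot(u/2)$. Then
\begin{equation}\label{eq:Lam}
u=\pi-2\arctan\frac\Lambda r,\qquad\Lambda_t\pm\Lambda_r=-\frac{r(p\pm w)}{1-\cos u}.
\end{equation}

\begin{lemma}\label{lem:inward}
There is $r_0\approx\eta$ such that, for $t\in J_5$ and $r_0\le r\le t/2$,
\[
|u-\pi|\le1,\qquad|\Lambda|\lesssim\eta,\qquad|\Lambda(t,r)-\Lambda(t,r_0)|\lesssim\eta\sqrt r .
\]
Moreover, $\int_{J_5}r^2(p^2+w^2)\,dt\lesssim\eta^2$ for $r_0\le r\le2^{-6}$.
\end{lemma}

\begin{proof}
For $m=r^2$ the right side of \eqref{eq:vir} is $2r((1+\cos u)p^2-w^2\cos u)$, which is nonnegative where $\cos u\le0$. Let $t_1\in J_5$ and
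\[
\Omega(t_1,r_1)=\{r_1+|t-t_1|\le r\le t/2\}.
\]
Suppose that $|u-\pi|\le\pi/2$ on this triangle, and let $(t_2,r_2)$ be one of its points. Integrating \eqref{eq:vir} over $\Omega(t_2,r_2)\subset\Omega(t_1,r_1)$, we get
\begin{equation}\label{eq:null}
\int r^2(p\pm w)^2\,dr\lesssim\eta^2\quad\text{along the side }t-t_2=\pm(r-r_2).
\end{equation}
By \eqref{eq:Lam}, $\Lambda$ changes by $O(\eta\sqrt d)$ along any piece of length $d$ of such a side. Since $|\Lambda|\lesssim\eta$ on the ray, we obtain $|\Lambda|\lesssim\eta$ and $|u-\pi|\le C\eta/r$ throughout $\Omega(t_1,r_1)$. This improves the assumption to $|u-\pi|\le1$ as long as $r_1\ge r_0:=C\eta$. By continuity in $r_1$, starting from $r_1=t_1/2$, these bounds hold on $\Omega(t_1,r_0)$.

To compare $\Lambda(t,r)$ with $\Lambda(t,r_0)$, join the two points by null segments through $(t+d,r_0+d)$, where $d=(r-r_0)/2$, and use \eqref{eq:null} twice. For the last assertion, integrate \eqref{eq:vir} over the trapezoid $\bigcup_{t\in J_5}\Omega(t,r)$.
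\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
At $t=1$ we have $r|u-\pi|\lesssim\eta$. This follows from Lemma~\ref{lem:inward} for $r_0\le r\le\frac12$, and from the boundedness of $u$ for $r\le r_0$. In the original variables, $\sup_{r\le t/2}r|u-\pi|\lesssim t\eta(t)$. Now use \eqref{eq:eta}. If $\lambda$ is the scale of the widest bubble, then $|u(t,\lambda(t))-\pi|\to\pi/2$, and \eqref{eq:dini} follows.
\end{proof}

\section{Control of the scale of a single bubble}\label{sec:mod}

We now prove Theorem~\ref{thm:main}(a). Let $u$ satisfy \eqref{eq:rate}. Fix $U\in C_c^\infty(0,\infty)$ with $0\le U\le1$ and $U=1$ on $[\frac1{10},10]$. By the implicit function theorem, we may replace $\lambda$ by an asymptotic $C^1$ function for which $\eps=u-Q_\lambda$ satisfies
\begin{equation}\label{eq:orth}
\int_0^\infty\eps\,\sn\,U\,\frac{dr}{r^2}=0,\qquad U=U(r/\lambda).
\end{equation}
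We show that this $\lambda$ has $\Sigma(\lambda)<\infty$.

Rescale as in Section~\ref{sec:univ}. Let $R=2^{-10}$, and let $\chi(r)$ be a smooth nonnegative cutoff equal to $1$ on $[0,R]$ and to $0$ on $[2R,\infty)$. Unmarked integrals are taken with respect to $dr$ over $(0,2R)$, and $\|\eps\|_\infty$ is the supremum over that interval. Put
\begin{gather*}
\cE=\int\Big(p^2+\eps_r^2+\frac{\eps^2}{r^2}\Big)r,\qquad b=\frac{\lambda'}\lambda,\\
h=\frac{1-\cs}2=\frac{r^2}{r^2+\lambda^2},\qquad\tilde w=\eps_r-\frac{\cs}r\eps=\sn\Big(\frac\eps\sn\Big)_r .
\end{gather*}
Thus $\|\eps\|_\infty^2\lesssim\cE=o(1)$ on $J_5$. We have $r\sn_r=\sn\cs$, $r\cs_r=-\sn^2$ and $rh_r=(1+\cs)h=\sn^2/2$. On functions of $r/\lambda$, $\partial_t=-b\,r\partial_r$. The equations are
\begin{equation}\label{eq:sys}
\eps_t=p+b\sn,\qquad p_t=\frac1h(h\tilde w)_r+\frac N{r^2},
\end{equation}
where
\[
N=\eps\cos2Q_\lambda+\tfrac12\sin2Q_\lambda-\tfrac12\sin(2Q_\lambda+2\eps)=2\sn\cs\,\eps^2+O(|\eps|^3).
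\]
Differentiating \eqref{eq:orth} gives
\begin{equation}\label{eq:b}
|b|\lesssim\lambda\Big|\int\frac{p\,\sn\,U}{r^2}\Big|,\qquad\text{so}\qquad|\lambda'|\lesssim\cE^{1/2}.
\end{equation}
By \eqref{eq:orth}, $\eps$ vanishes at some $r_1\approx\lambda$, so that $\eps=\sn\int_{r_1}^r\tilde w/\sn$. Hardy's inequality and $w=\tilde w+O(\eps^2/r)$ then give
\begin{equation}\label{eq:coer}
\cE\lesssim\int(p^2+w^2)r .
\end{equation}

\subsection{The local energy}

\begin{lemma}\label{lem:energy}
On $J_4$ we have $\lambda\lesssim\eta$, $\cE\lesssim\eta^2L$ and $\int|\eps|\lesssim\eta$. Moreover,
\[
\sup_{J_2}\cE\lesssim\eta^2+L\sup_{J_3}\lambda^2 .
\]
\end{lemma}

\begin{proof}
Since $u(t,\lambda)=\pi/2+o(1)$, Lemma~\ref{lem:inward} gives $\lambda<r_0$. For $n\le4$ put
\[
K_n=\eta^2+\int_{J_{n+1}}\int_{r_0}^{2R}\Lambda^2\,\frac{dr}r\,dt .
\]
We claim that $\sup_{J_n}\cE\lesssim K_n$. First,
\[
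\int_{J_{n+1}}\int r^3(p^2+u_r^2)\,dt\lesssim K_n .
\]
For $r\le r_0$ this follows from the energy bound. For $r\ge r_0$ it follows from Lemma~\ref{lem:inward} and $|\sin u|\le2|\Lambda|/r$. By the same lemma, the space-time integral of $p^2+w^2+\sin^2u$ over $J_5\times[R,4R]$ is $O(\eta^2)$. This controls the terms containing $\chi'$ below.

Let $\zeta(t)$ be a cutoff to $J_{n+1}$ which equals $1$ on $J_n$. Test the virial identity
\[
\partial_t(r^2u_tu_r)=\tfrac12\partial_r(r^2u_t^2+r^2u_r^2-\sin^2u)-ru_t^2
\]
against $\zeta^2\chi$. By Cauchy--Schwarz, $\iint\zeta^2\chi\,rp^2\lesssim K_n$.

Next integrate \eqref{eq:vir} with $m=-\zeta^2\chi\,r^2\cs$. Apart from the term with $\chi'$, the coefficient of $w^2$ is
\[
\zeta^2\chi\,r(\sn^2+2\cs\cos u)\ge\tfrac12\zeta^2\chi\,r ,
\]
and that of $p^2$ is $O(\zeta^2\chi r)$. Also $|m_t|\lesssim\chi(\zeta^2r|\lambda'|+|\zeta\zeta'|r^2)$. Therefore $\iint\zeta^2\chi\,rw^2\lesssim K_n$.

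So the integral of $r(p^2+w^2)$ over $J_n\times(0,4R)$ is $O(K_n)$. The identity \eqref{eq:en}, multiplied by $\chi(r/2)$, turns this into a bound at each time. With \eqref{eq:coer}, the claim follows.

For $n=4$ we obtain $\cE\lesssim\eta^2L$. Hence $|\Lambda(t,r_0)-\lambda|\lesssim r_0\|\eps\|_\infty\lesssim\eta^2L^{1/2}$ on $J_4$. By Lemma~\ref{lem:inward},
\[
|\Lambda-\lambda|\lesssim\eta\sqrt r\qquad(t\in J_4,\ r_0\le r\le2R).
\]
By \eqref{eq:Lam}, $|\eps|\lesssim\eta r^{-1/2}$ in this range, and so $\int|\eps|\lesssim\eta$. Inserting the same bound in $K_2$ gives the last assertion.
\end{proof}

\subsection{An almost monotone momentum}
Define
\[
\Pi=\int\chi hp,\qquad\phi(r)=\frac1{h(r)}\int_0^rhp\,d\rho,\qquad D=\int\chi\,\sn h\,\frac{\phi^2}{r^2}\ge0 .
\]
For orientation, if $p=\partial_tQ_\lambda$ then $\Pi\approx-2\lambda'|\log\lambda|$ and $D\approx(\lambda')^2/\lambda$.

\begin{prop}\label{prop:mono}
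For all $t_1<t_2$ in $J_4$,
\[
\Pi(t_2)-\Pi(t_1)=(1+o(1))\int_{t_1}^{t_2}D\,dt+O(\eta).
\]
\end{prop}

\begin{proof}
Put
\[
W=\int\frac{\eps^2}{r^2},\qquad W_0=\int U\frac{\eps^2}{r^2},\qquad D_*=\int\chi\,\sn^{3/4}\frac{\phi^2}{r^2}.
\]
We write $\mathrm{Err}$ for any quantity bounded by $o(1)(D+W)+C\cE$.

\smallskip
\textbf{Step 1}: \emph{Preliminary bounds.} By definition and Cauchy--Schwarz,
\begin{equation}\label{eq:phi}
p=\phi_r+\frac{1+\cs}r\phi,\qquad|\phi|\lesssim\cE^{1/2}\log^{1/2}(2+r/\lambda).
\end{equation}
Integrating by parts in \eqref{eq:b} gives $|b|\lesssim\lambda^{-2}\int_{r\approx\lambda}|\phi|$. Hence
\begin{equation}\label{eq:bD}
\lambda b^2\lesssim D,\qquad|b|\int\chi\,\sn\frac{|\phi|}r\lesssim(DD_*)^{1/2},
\end{equation}
where the second bound uses $\int\sn^{5/4}\lesssim\lambda$. By \eqref{eq:sys}, $\phi_t=\tilde w+\mathcal R$ with
\[
\mathcal R=\frac1h\int_0^r\Big(h_tp+\frac{hN}{\rho^2}\Big)d\rho-\frac{h_t}h\phi .
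\]
Since $h_t=-2bh(1-h)$ and $h$ increases in $r$, we have $|\mathcal R|\lesssim|b|\cE^{1/2}+W$. Moreover,
\[
\int\sn^{3/4}\log^{1/2}(2+r/\lambda)\frac{|\eps|}r\lesssim\min\big(\|\eps\|_\infty,(\lambda W)^{1/2}\big).
\]
Combining these bounds,
\begin{equation}\label{eq:cubic}
\int\sn^{3/4}\frac{|\eps|}r\big(|\mathcal R|+|b||\phi|\big)\lesssim\cE^{1/2}\big((DW)^{1/2}+W\big)=\mathrm{Err}.
\end{equation}

\smallskip
\textbf{Step 2}: \emph{The quadratic correction.} Let $f$ be a function of $r/\lambda$ with $|f|+|rf_r|\lesssim\sn^{3/4}$, and put $\mathcal C_f=\int\chi f\eps\phi/r$. Then $|\mathcal C_f|\lesssim\cE$. Differentiate in $t$, use \eqref{eq:sys}, \eqref{eq:phi} and \eqref{eq:cubic}, and integrate $\phi\phi_r$ and $\eps\eps_r$ by parts. The terms with $\chi'$ are $O(\cE)$, and we find
\begin{equation}\label{eq:Cf}
\begin{split}
\mathcal C_f'={}&\frac12\int\chi\big[(3+2\cs)f-rf_r\big]\frac{\phi^2}{r^2}+\frac12\int\chi\big[(1-2\cs)f-rf_r\big]\frac{\eps^2}{r^2}\\
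&+b\int\chi f\sn\frac\phi r+\mathrm{Err}.
\end{split}
\end{equation}
Take $f=\sn h$, for which $rf_r=(1+2\cs)f$. By \eqref{eq:phi} and one integration by parts, the third term equals $\frac b2\int\chi\sn^2p+O(\cE)$. Thus
\[
\mathcal C_{\sn h}'=D-2\int\chi\,\sn\cs h\frac{\eps^2}{r^2}+\frac b2\int\chi\sn^2p+\mathrm{Err}.
\]
On the other hand, \eqref{eq:sys} gives
\[
\Pi'=-\int\chi'h\tilde w+2\int\chi\,\sn\cs h\frac{\eps^2}{r^2}-\frac b2\int\chi\sn^2p+\mathrm{Err}.
\]
The indefinite quadratic terms cancel in the sum:
\begin{equation}\label{eq:key}
(\Pi+\mathcal C_{\sn h})'=D-\int\chi'h\tilde w+\mathrm{Err}.
\end{equation}
It remains to control the quantity $W$ contained in $\mathrm{Err}$. We need three inequalities for this. The first is \eqref{eq:Cf} with $f=\sn^{3/4}$. Its first bracket is $(3+\frac54\cs)f\ge f$, so by \eqref{eq:bD}
\begin{equation}\label{eq:I}
\tfrac12D_*\le\mathcal C_{\sn^{3/4}}'+CW+C(DD_*)^{1/2}+\mathrm{Err}.
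\end{equation}

\smallskip
\textbf{Step 3}: \emph{A Morawetz inequality.} Let $z=r^{1/2}\eps$ and $P=r^{1/2}p$. Then
\[
z_t=P+br^{1/2}\sn,\qquad P_t=z_{rr}-Vz+r^{-3/2}N,\qquad V=\frac{\frac34-2\sn^2}{r^2}.
\]
The functional $\mathcal M=-\int\chi Pz_r$ satisfies $|\mathcal M|\lesssim\cE$ and
\begin{align*}
\mathcal M'={}&\int\chi\Big(\frac34-2\sn^2(1-\cs)\Big)\frac{\eps^2}{r^2}-b\int\chi\,p\,\sn\Big(\cs+\frac12\Big)\\
&-\int\chi\frac N{r^2}\Big(r\eps_r+\frac\eps2\Big)+O(\cE).
\end{align*}
In the first term, $2\sn^2(1-\cs)\le4\sn^2\le\frac14+4U$. In the second we insert \eqref{eq:phi} and integrate by parts. By \eqref{eq:bD} this gives $O((DD_*)^{1/2})$, together with a term containing $\chi'$ which is bounded by
\[
C|b|\lambda\sup|\phi|\lesssim\lambda b^2+\lambda\sup\phi^2\lesssim D+\cE .
\]
For the third, let $G(Q_\lambda,\eps)$ be the primitive of $N$ in $\eps$ vanishing at $\eps=0$. Both $G$ and its derivative in the first variable are $O(|\eps|^3)$. Hence $N\eps_r=\partial_r[G(Q_\lambda,\eps)]+O(|\eps|^3/r)$, and after an integration by parts this term is $\mathrm{Err}$. Altogether,
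\begin{equation}\label{eq:II}
\tfrac12W\le\mathcal M'+4W_0+C(DD_*)^{1/2}+CD+\mathrm{Err}.
\end{equation}

\smallskip
\textbf{Step 4}: \emph{The region $r\approx\lambda$.} Let $\Theta(r)=\int_0^r\eps\,\sn\,U\rho^{-2}\,d\rho$. By \eqref{eq:orth}, it is supported in $r\approx\lambda$. Put $\mathcal K=-\int\Theta\phi/\sn$, so that $|\mathcal K|\lesssim\cE$. We have
\[
-\int\frac{\Theta\tilde w}\sn=\int\Theta_r\frac\eps\sn=W_0 .
\]
Since $|\Theta|\lesssim\lambda^{-2}\int_{r\approx\lambda}|\eps|$, the terms of $\mathcal K'$ containing $\mathcal R$ or $\partial_t\sn$ are estimated as in \eqref{eq:cubic}. Finally, \eqref{eq:sys}, \eqref{eq:phi} and an integration by parts give
\[
|\Theta_t|\lesssim\lambda^{-2}|\phi|+\lambda^{-3}\int_{r\approx\lambda}|\phi|+\lambda^{-1}|b| .
\]
So $\int|\Theta_t\phi|/\sn\lesssim D$ by \eqref{eq:bD}, and
\begin{equation}\label{eq:III}
W_0\le\mathcal K'+CD+\mathrm{Err}.
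\end{equation}

\smallskip
\textbf{Step 5}: \emph{Conclusion.} Write $[\,\cdot\,]=\int_{t_1}^{t_2}\cdot\,dt$. By Lemma~\ref{lem:energy}, $\cE\lesssim\eta$, so all the quadratic functionals above are $O(\eta)$. Integrating \eqref{eq:I}, \eqref{eq:II} and \eqref{eq:III} gives
\begin{gather*}
[D_*]\lesssim\eta+[W]+[D],\\
[W]\lesssim\eta+[W_0]+[D]+[D]^{1/2}[D_*]^{1/2},\\
[W_0]\lesssim\eta+[D]+o(1)[W].
\end{gather*}
It follows that $[W]\lesssim\eta+[D]$. Also $[\int|\chi'\tilde w|]\lesssim\eta$, by Lemma~\ref{lem:inward} and $\tilde w=w+O(\eps^2/r)$. Now integrate \eqref{eq:key}.
\end{proof}

We also need an upper bound for $D$, with a gain of one logarithm.

\begin{lemma}\label{lem:D}
We have $\int_{J_2}\lambda D\,dt\lesssim\eta^2/L+\sup_{J_3}\lambda^2$.
\end{lemma}

\begin{proof}
By Hardy's inequality,
\[
\lambda D=2\lambda^2\int\chi\frac{(h\phi)^2}{r^3}\lesssim\lambda^2\int\frac{h^2p^2}r=\frac12\int rh(1+\cs)p^2 .
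\]
Let $\psi(r)=\min(1,L^{-1}\log(R/r))$ for $r\le R$, and $\psi=0$ for $r\ge R$. Use \eqref{eq:vir} with $m=r^2h\psi$. Its right side equals
\[
rh\psi\big[3(1+\cs)p^2+(1-\cs)w^2\big]+O\big(L^{-1}+\|\eps\|_\infty+|\lambda'|\big)\,r(p^2+w^2).
\]
Here $\|\eps\|_\infty+|\lambda'|\lesssim L^{-1}$ by Lemma~\ref{lem:energy}. Since $r\psi\lesssim L^{-1}$, we also have $|\int mpw|\lesssim\cE/L$. Integrating over $J_2$ gives
\[
\int_{J_2}\int rh\psi(1+\cs)p^2\,dt\lesssim L^{-1}\sup_{J_2}\cE .
\]
The factor $\psi$ can be dropped, because $\psi\ge\frac13$ for $r\le\eta^{1/2}$ and $1+\cs\lesssim\eta$ for $r\ge\eta^{1/2}$. The claim now follows from Lemma~\ref{lem:energy}.
\end{proof}

\subsection{The scale is almost affine}

\begin{prop}\label{prop:affine}
On $J_2$, the function $\lambda$ differs from an affine function by $O(\eta/L)$.
\end{prop}

\begin{proof}
Put
\[
\Xi=\int_0^\lambda\Big(\int\frac{2\chi r^3}{(r^2+\mu^2)^2}\Big)d\mu-\int\chi h\eps .
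\]
The first term is $2\lambda\log(1/\lambda)+O(\lambda)$, and its time derivative is $b\int\chi h\sn$. Since $\lambda\lesssim\eta$, we have $\lambda\log(\eta/\lambda)=O(\eta)$. So Lemma~\ref{lem:energy} and \eqref{eq:sys} give, on $J_4$,
\begin{equation}\label{eq:Xi}
\Xi=2L\lambda+O(\eta),\qquad\Xi'=-\Pi+\frac b2\int\chi\sn^2\eps=-\Pi+O(\eta).
\end{equation}
By Proposition~\ref{prop:mono}, $\Pi$ is within $O(\eta)$ of a nondecreasing function. Hence the positive function $L\lambda$ is within $O(\eta)$ of a concave function on $J_4$. After adding $C\eta$, we may take the latter to be nonnegative. The maximum and minimum on $J_3$ of such a function are comparable. Therefore
\[
a:=\sup_{J_3}\lambda\le C\inf_{J_3}\lambda+C\eta/L .
\]
If $a\le2C\eta/L$, the zero function serves as the affine function. Otherwise $\lambda\approx a$ on $J_3$, and Lemma~\ref{lem:D} gives
\[
\int_{J_2}D\,dt\lesssim\frac{\eta^2}{aL}+a\lesssim\eta .
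\]
By Proposition~\ref{prop:mono}, $\Pi$ is then constant on $J_2$ up to $O(\eta)$. The claim follows from \eqref{eq:Xi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(a)}]
Return to the original variables. Put $\eta_j=\eta(2^{-j})$ and $\gamma_j=\eta_j/\log(1/\eta_j)$. By \eqref{eq:eta}, $\sum\eta_j^2<\infty$, and $\gamma_{j+1}\le\frac32\gamma_j$ for large $j$. By Lemma~\ref{lem:energy}, $\sup_{I_j}\omega\lesssim\eta_j$. Proposition~\ref{prop:affine} with $t_0=2^{-j}$ gives constants $A_j,B_j$ such that
\[
\omega(t)=A_j+\frac{B_j}{2^jt}+O(\gamma_j)\qquad\text{on }I_j\cup I_{j+1}.
\]
Let $d_j=\omega(2^{-j-1})-\omega(2^{-j})$. Then $d_j=B_j+O(\gamma_j)$ and $d_{j+1}=2B_j+O(\gamma_j)$, so
\[
d_j=\tfrac12d_{j+1}+O(\gamma_j).
\]
Since $(d_j)$ is bounded, iteration gives $|d_j|\lesssim\sum_{i\ge0}2^{-i}\gamma_{j+i}\lesssim\gamma_j$. Hence $|B_j|\lesssim\gamma_j$ and $\osc_{I_j}\omega\lesssim\gamma_j$. The function $x\log(1/x)$ is increasing and concave near $0$, and so it is subadditive there. It follows that
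\[
\osc_{I_j}(\omega\log\omega)\lesssim\gamma_j\log(1/\gamma_j)\lesssim\eta_j .
\]
Thus $\Sigma(\lambda)<\infty$.
\end{proof}

\section{Realization of the admissible rates}

Let $\tau=\log(1/t)$, and let dots denote $\tau$-derivatives. Then $\lambda'=\omega-\dot\omega$ and $t\lambda''=\ddot\omega-\dot\omega$. So Theorem~\ref{thm:constr} applies whenever $\omega\to0$ and
\begin{equation}\label{eq:suff}
\mathcal I(\omega):=\omega+\frac{\dot\omega^2}\omega+(|\dot\omega|+|\ddot\omega|)|\log\omega|\in L^2(d\tau)\quad\text{near }\tau=\infty .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(b)}]
Fix a smooth nondecreasing $\theta:[0,1]\to[0,1]$ with $\theta(x)=x^3$ near $0$ and $\theta=1$ near $1$. Given small values $0<a_-\le a_+$ at the two ends of a $\tau$-interval of length $d\le1$, we join them by
\[
\tilde\omega=a_-+(a_+-a_-)\theta(x).
\]
Here $x\in[0,1]$ is the affine coordinate which vanishes at the end with value $a_-$. Such pieces fit together to form a $C^2$ function. We have
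\[
\tilde\omega\ge a_+\theta,\qquad(\theta')^2\lesssim\theta,\qquad(|\theta'|+|\theta''|)|\log\theta|\lesssim1 ,
\]
and $(a_+-a_-)|\log a_+|\lesssim|a_+\log a_+-a_-\log a_-|$. Therefore
\begin{equation}\label{eq:piece}
\mathcal I(\tilde\omega)\lesssim d^{-2}\big(a_++|a_+\log a_+-a_-\log a_-|\big).
\end{equation}

Let $a_j=\sup_{I_j}\omega$. Consecutive intervals share an endpoint, so $\Sigma(\lambda)<\infty$ implies
\[
\sum_j\big(a_j^2+|a_{j+1}\log a_{j+1}-a_j\log a_j|^2\big)<\infty .
\]
Assign the value $a_j$ to the midpoint of $I_j$ and the value $\min(a_j,a_{j+1})$ to the common endpoint of $I_j$ and $I_{j+1}$. Interpolate as above. Then $\sup_{I_j}\tilde\omega=a_j$, and \eqref{eq:suff} holds by \eqref{eq:piece}. So $\tilde\lambda=t\tilde\omega$ is a blow up rate.

Now let $\lambda$ be tame. Divide $I_j$ into $n_j$ pieces of equal $\tau$-length, and interpolate the values of $\omega$ at the division points. By \eqref{eq:piece},
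\[
\mathcal I(\tilde\omega)\lesssim n_j^2\Big(\sup_{I_j}\omega+\osc_{I_j}(\omega\log\omega)\Big)\qquad\text{on }I_j .
\]
Choose $n_j\to\infty$ so slowly that the right side is still square summable. Then $t\tilde\omega$ is a blow up rate. Tameness gives $\tilde\omega/\omega\to1$, so $\lambda$ is a blow up rate as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Necessity is Theorem~\ref{thm:univ}. Assume \eqref{eq:dini}, that is, $\omega\in L^2(d\tau)$. If $\omega$ is monotone, then $\sum_j(\sup_{I_j}\omega)^2$ and $\sum_j\osc_{I_j}(\omega\log\omega)$ both converge. This settles the tame case, by Theorem~\ref{thm:main}(b).

A logarithmico-exponential function and its derivatives are eventually monotone \cite{Ha}. So if such a function has a finite limit as $\tau\to\infty$, its derivative tends to $0$. In our case $\omega$ decreases to $0$. Applying the preceding remark to $\omega^{1/4}$ and to $|\dot\omega|^{1/4}$, we get $|\dot\omega|\le\omega^{3/4}$ and $|\ddot\omega|\le|\dot\omega|^{3/4}$ for large $\tau$. Hence $\mathcal I(\omega)^2\lesssim\omega^2+|\dot\omega|$, which is integrable. Thus \eqref{eq:suff} holds.
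\end{proof}

\end{document}
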